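# On Radius Approximation in Undirected Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $\tilde O(m^{1+1/k})$ time, the algorithm of Cairo, Grossi and Rizzi approximates the diameter and the radius of an undirected graph within a factor $2-2^{-\Theta(k)}$. Known lower bounds leave room for a factor $2-\Theta(1/k)$, an exponentially larger advantage over the trivial factor $2$. We prove that the exponential loss is inherent for the radius. Our assumption is that brute force is optimal for detecting a triangle in graphs of small polynomial degree.

- A $(2-2^{-k})$-approximation of the radius of a sparse unweighted undirected graph requires $m^{1+\Omega(1/k)}$ time. This matches the upper bound up to the constant in the $\Omega$, and shows that factor $2$ is optimal in near-linear time.
- Constructing a spanner with $n^{1+O(1/k)}$ edges, constant stretch and additive error $2^k$ requires $m^{1+\Omega(1/k)}$ time, although such spanners exist with additive error quasi-polynomial in $k$.

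## 1 Introduction

The eccentricity of a vertex is its distance to the farthest vertex. The largest eccentricity in a graph is the *diameter*, and the smallest is the *radius*. All graphs in this paper are undirected and unweighted, with $n$ vertices and $m$ edges. The following algorithms apply to both parameters:

1. a breadth-first search from every vertex gives the exact answer in $O(mn)$ time,
2. a single search gives a $2$-approximation in $O(m)$ time, and
3. for each $k\ge1$, Cairo, Grossi and Rizzi [CGR16], extending [RV13], give an almost-$(2-2^{-k})$-approximation in $\tilde O(mn^{1/(k+1)})$ time.

Here "almost" allows a constant additive error. The third algorithm was recently derandomized [KRQV26].

The lower bounds have a different shape. For the diameter, reductions from $k$-Orthogonal Vectors show that a ratio below $2-1/k$ needs $m^{1+1/(k-1)-o(1)}$ time [BRSVW18, DLV21]. So the exponent for ratio $2-\varepsilon$ is between $1+\Omega(\varepsilon)$ and $1+O(1/\log(1/\varepsilon))$. Abboud, Dalirrooyfard, Li and Vassilevska Williams [ADLV23] highlight this mismatch of rates. They suggest attacking it with other hypotheses, because reductions from satisfiability face a nondeterministic barrier [Li21].

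Less is known for the radius. A ratio below $3/2$ needs quadratic time under the Hitting Set conjecture [AVW16], and we know of no superlinear lower bound for larger ratios.

> *Must the advantage over factor $2$ shrink exponentially as the running time approaches linear?*

**The Exponential Rate is Right for Radius.** We answer this question for the radius. Our starting point is triangle detection in graphs of maximum degree $\Delta$. It takes $O(n\Delta^2)$ time to try all paths of length two.

**Hypothesis 1.1.** There is a constant $\gamma\in(0,1/2]$ such that, for every $\eta>0$, no randomized algorithm detects triangles in $n$-vertex graphs of maximum degree $\Delta=n^\gamma$ in $O(n\Delta^{2-\eta})$ time.

The case $\gamma=1/2$ is the assumption under which Abboud, Bringmann, Khoury and Zamir [ABKZ22] proved hardness of $4$-cycle detection. Any one value of $\gamma$, however small, suffices for us.

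**Theorem 1.2.** Under Hypothesis 1.1, there is $c>0$ such that, for every integer $k\ge1$, no randomized algorithm $(2-2^{-k})$-approximates the radius in $O(m^{1+c/k})$ time. This holds even when $m=O(n)$ and any constant additive error is allowed.

Together with [CGR16], this determines the optimal exponent for an almost-$(2-\varepsilon)$-approximation of the radius:
$$1+\Theta\!\left(\frac1{\log(1/\varepsilon)}\right).$$

The corresponding question for the diameter remains open, since our graphs have nearly the same diameter in the YES and NO cases. Theorem 1.2 does show that a diameter algorithm with a subexponential loss could not also work for the radius, as the three algorithms above do.

**Spanners are Harder to Find.** A similar exponential loss appears in the construction of spanners. An $(\alpha,\beta)$-*spanner* of $G$ is a subgraph $G'$ with $d_{G'}\le\alpha d_G+\beta$. For every fixed $\alpha>1$, spanners with $O_k(n^{1+1/k})$ edges and $\beta=2^{O(\log k\log\log k)}$ exist [EP04]. The construction of [EN19] that runs in $\tilde O(mn^{1/k})$ time has $\beta=2^{O(k\log k)}$. We show that an exponential dependence on $k$ is unavoidable at this speed.

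**Theorem 1.3.** Under Hypothesis 1.1, for every $\alpha\ge1$ there is $c>0$ such that, for all sufficiently large $k$, no randomized algorithm computes an $(\alpha,2^k)$-spanner with $O(n^{1+c/k})$ edges in $O(m^{1+c/k})$ time.

### 1.1 Related Work

Several fine-grained hypotheses have recently fallen. The 3SUM and APSP hypotheses were refuted by Alman and Vassilevska Williams [AV26], and refutations of ETH have been announced (see [Fis26]). The triangle algorithm of [AV26] is for lopsided graphs and does not contradict Hypothesis 1.1. For graphs of small degree, the speedups we know of save only logarithmic and word-size factors [PW26]. Both of our theorems are proved by unconditional reductions.

We use several earlier ideas.

- Lemma 2.3 adapts the dense-piece removal and random slicing of [ABKZ22].
- Lines in high-dimensional grids are a standard tool in lower bounds on the size of shortcut sets and spanners [Hes03, AB17].
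- Vertices that hold lists of partial information appear in the diameter reductions of [BRSVW18, Li21, DLV21].
- Gluing two copies of a graph along the candidate centers is familiar from radius reductions, e.g. [AHRVW19].

### 1.2 Organization

Section 2 contains preliminaries. Section 3 constructs a graph that hides a line, and derives Theorem 1.3 as a first application. Section 4 proves Theorem 1.2. Appendix A proves a preprocessing lemma.

## 2 Preliminaries

We work in the word RAM with bounded-error randomization. "With high probability" (w.h.p.) means with probability $1-o(1)$. The factors hidden by $O(\cdot)$ in size and time bounds may depend on all constant parameters, including $k$.

For $y\in\mathbb Z_q^d$, let $\|y\|$ be the average, over the $d$ coordinates, of the cyclic distance from $y_i$ to $0$. Then $\|y-y'\|$ is a metric.

**Lemma 2.1.** Fix an odd $R\ge3$ and let $d\to\infty$. A uniform $y\in\mathbb Z_R^d$ has $\|y\|\ge R/5$ w.h.p.

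*Proof.* The coordinates contribute independently, each with mean $(R^2-1)/(4R)\ge 2R/9$. ∎

**Definition 2.2.** A tripartite graph with parts $U,V,W$ is *$(n,D)$-thin* if it has at most $n$ vertices, its degrees are at most $D$, and any two vertices have at most $D^{0.1}$ common neighbors.

**Lemma 2.3.** Under Hypothesis 1.1, there is an integer $A$ such that, for every $\eta>0$, triangle detection in $(n,D)$-thin graphs with $n\le D^A$ has no $O(nD^{2-\eta})$-time algorithm.

The proof is in Appendix A. From now on, $A$ is fixed, $G$ is such a thin graph, and $D\to\infty$.

## 3 Hiding a line in a sparse graph

We turn $G$ into a graph of size polynomially below $nD^2$ whose nodes have locations in a torus. A triangle produces a path that crosses the torus at speed $\Omega(R)$. Long paths that do not use a triangle have speed at most about $1$.

**Lemma 3.1.** For every odd $R\ge3$ there is $\mu=\mu(A,R)\in(0,0.1]$ such that the following holds for all constants $\tau\in(0,1]$ and $L\in\mathbb N$. Put
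$$d=\lceil\tau\ln D\rceil,\qquad \kappa=D^{\mu\tau},\qquad J=\lceil1/(\mu\tau)\rceil,$$
and let $Z$ be a set with $|Z|(RL)^d\le D^{0.1}$. For each $u\in U$, choose independently and uniformly
$$z(u)\in Z,\qquad y(u)\in\mathbb Z_{RL}^d,\qquad \theta(u)\in\{-\tfrac{R-1}2,\dots,\tfrac{R-1}2\}^d.$$

In $\tilde O(nD^2/\kappa)$ time one can build a graph $H$ with $O(nD^2/\kappa^2)$ nodes and $O(nD^2/\kappa)$ edges. Each node *lies over* a vertex of $G$, and has a *context* in $Z$ and a *location* in $\mathbb Z_{RL}^d$. Adjacent nodes lie over adjacent vertices and have equal contexts. Say that a path *circles* if two of its nodes, three steps apart, lie over the same vertex. Then w.h.p.:

- **(a)** If $u\in U$ is in a triangle, $H$ has a path of length $3L$, with context $z(u)$, from location $y(u)$ to location $y(u)+L\theta(u)$.
- **(b)** If a simple path of length $\ell$ does not circle, its end locations are at distance at most $\ell+J$.
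- **(c)** All degrees in $H$ are $O(\kappa)$.

Note that if $G$ is triangle-free, no path circles.

*Proof.* Let $\Lambda=|Z|(RL)^d$, $P=\lceil D/\kappa\rceil$ and $P'=\lceil P/\Lambda\rceil\ge D^{0.8}$.

**The graph.** Let $Y_s$ be $U,V,W$ for $s\equiv0,1,2\pmod 3$, respectively. For $-2\le s<3L$, choose independent uniformly random functions $r_s$ on $Y_s$, with range $[P']$ if $3\mid s$ and range $[P]$ otherwise. Define hash functions by $h_s=r_s$ if $3\nmid s$, and
$$h_{3t}(u)=\big(z(u),\;y(u)+t\theta(u),\;r_{3t}(u)\big).$$
Each $h_s$ has a codomain of size at most $2P$.

The graph $H$ has layers $0,\dots,3L$. Layer $s$ consists of all triples $(x,p,q)$ with $x\in Y_s$, $p$ in the codomain of $h_{s-1}$, and $q$ in the codomain of $h_{s-2}$. This node lies over $x$. For every edge $xx'$ of $G$ between $Y_s$ and $Y_{s+1}$, and every $p$, join
$$(x,\;p,\;h_{s-2}(x'))\text{ in layer }s\qquad\text{to}\qquad(x',\;h_s(x),\;p)\text{ in layer }s+1.$$
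There are $O(nP^2)$ nodes and $O(nDP)$ edges, as claimed.

A node over $u$ in layer $3t$ has context $z(u)$ and location $y(u)+t\theta(u)$. A node in layer $3t+1$ or $3t+2$ holds a value from the codomain of $h_{3t}$, and takes its context and location from that value. No edge changes the context. The location changes only on an edge from layer $3t+2$ to a node over some $u$ in layer $3t+3$. It changes from $y(u)+t\theta(u)$ to $y(u)+(t+1)\theta(u)$, and we *label* this edge $(u,t)$.

For (a), let $x_s$ be the vertex of the triangle in $Y_s$. The nodes $(x_s,h_{s-1}(x_{s-1}),h_{s-2}(x_{s-2}))$ form the required path.

We record two consequences of the edge rule.

- **(i)** A node over $x$ has at most one neighbor over each neighbor $x'$ of $x$. That neighbor exists exactly when one particular hash value of $x'$ equals a value held by the node. Hence a simple path lies over a *non-backtracking* walk, meaning that $x_{i+2}\ne x_i$ for all $i$.
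- **(ii)** If three consecutive edges go between layers $s$ and $s+3$, the vertices under their two ends collide under $h_s$. If two consecutive edges go from layer $s$ to $s+1$ and back, their ends collide under $h_s$. If they go to $s-1$ and back, their ends collide under $h_{s-3}$.

**Marked vertices.** For $\sigma\in\{\pm1\}^d$, call $u$ *$\sigma$-marked* if $|\langle\sigma,\theta(u)\rangle|>d/2$. By Hoeffding's inequality this has probability at most $\pi=2D^{-\tau/(2R^2)}$.

For each $t$, the pair $(z(u),y(u)+t\theta(u))$ is uniform and independent of $\theta(u)$. Also $\pi D/\Lambda\ge D^{0.8}$ and $2^d\le D$. Chernoff bounds therefore give the following w.h.p., for every $t$, every $\sigma$ and every value of this pair. Each vertex has at most $2D/\Lambda$ neighbors in $U$ with that value, and at most $2\pi D/\Lambda$ of them are $\sigma$-marked.

Fix $z,y,\theta$ with this property, so that only the $r_s$ remain random. By (i), every node has expected degree at most $D/P+2D/(\Lambda P')\le3\kappa$. Another Chernoff bound gives (c).

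**Counting short paths.** Consider non-backtracking walks $x_0,x_1,\dots$ of at most $J$ steps in $G$ that lift to $H$ from a given start node. A step is *new* if it enters a vertex not visited before, and *old* otherwise. For a vertex $v$ of $G$, a new step $x_ix_{i+1}$ is *$v$-special* if $x_{i+1}$ has a neighbor in $\{v,x_0,\dots,x_i\}\setminus\{x_i\}$.

Fix $x_0,\dots,x_i$. Whether this prefix lifts, and where its lift ends, depend only on the values of the $r_s$ at these vertices. Condition on those values. The values at all other vertices remain independent. By (i), the expected number of one-step extensions of the lift is at most

- $J$ by old steps,
- $3\kappa$ by new steps,
- $2\pi\kappa$ by new steps into $\sigma$-marked vertices, and
- $(J+1)D^{0.1}/P'\le D^{-1/2}$ by $v$-special steps, because $G$ is thin.

By induction, the expected number of lifted walks with a prescribed sequence of step types is at most the product of these bounds. There are $O(1)$ type sequences and $O(D^{A+2})$ start nodes, and $(3\kappa)^J=O(D^2)$. Put
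$$M=\lceil2R^2(A+6)/\tau\rceil,\qquad K=4A+10.$$
The expected number of lifted walks with at least $M$ new $\sigma$-marked steps is $O(D^{A+4}\pi^M)=O(D^{-2})$. The expected number with at least $K$ steps that are $v$-special is $O(D^{A+4-K/2})=O(D^{-A-1})$. We take union bounds over $\sigma$ and $v$, and one more over pairs of vertices. W.h.p.:

1. every simple path of length at most $J$ lies over at most $M$ distinct $\sigma$-marked vertices, for every $\sigma$;
2. the walk under every such path has fewer than $K$ steps that are $v$-special, for every $v$;
3. any two distinct vertices collide under fewer than $K$ of the functions $h_s$.

**A vertex recurs in few layers.** Take a simple path of length $\ell\le J$ that does not circle, and consider the walk under it.

We claim that every vertex $v$ has at most $2K$ distinct neighbors on this walk. Each such neighbor, other than $x_0$, is first entered either by a $v$-special step or by a new step out of $v$. With at most one exception, a new step out of $v$ follows an old step. It then begins a maximal run of new steps that is not the first run. The preceding run is followed by an old step, so it ends with a special step, because the walk does not backtrack. By item 2, the total is at most $1+(K-1)+1+(K-1)=2K$.

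Now fix $u$. Each occurrence of $u$, outside the last three positions, starts one of at most $(2K)^3$ three-step subwalks. Such a subwalk is neither closed nor backtracking. By (ii), it contains two distinct vertices that collide under a hash function. For a fixed subwalk, the two vertices are fixed, and the index of that function is a fixed shift of the starting layer. By item 3, the subwalk starts in fewer than $K$ different layers. Thus $u$ occurs in at most $B=8K^4+3$ layers.

**Proof of (b).** Set $\mu=1/\big(BR(2R^2(A+6)+1)\big)$, so that $BMR\le J$.

Erase loops from the sequence of locations along the path above. Each label is now used at most once. The difference of the end locations is congruent modulo $RL$ to a sum $\xi=\sum\pm\theta(u)\in\mathbb Z^d$ over the remaining labels. Let $\sigma$ be the sign vector of $\xi$. At most $BM$ remaining labels have a $\sigma$-marked vertex. So the distance between the end locations is at most
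$$\frac{\langle\sigma,\xi\rangle}d\le\frac\ell2+BM\cdot\frac R2\le\frac\ell2+\frac J2.$$
A path of arbitrary length $\ell$ splits into $\lceil\ell/J\rceil$ such pieces, which gives the bound $\ell+J$. ∎

**Proof of Theorem 1.3.** Apply Lemma 3.1 with an odd $R>25\alpha$, $|Z|=1$, $L=2^k$ and $\tau=1/(30k)$. For large $k$ we have $(RL)^d\le D^{0.1}$ and $J\le L$. Put $c=\mu/(60(A+2))$, so that $D^{(A+2)c/k}=\kappa^{1/2}$. On $H$, the supposed algorithm takes $O(nD^2/\kappa^{1/2})$ time and returns a spanner $H'$ with $O(nD^2/\kappa^{3/2})$ edges.

Suppose $G$ has a triangle. By (a) and Lemma 2.1, w.h.p. two nodes at distance at most $3L$ in $H$ have locations at distance at least $RL/5>5\alpha L$. They are joined in $H'$ by a simple path of length at most $(3\alpha+1)L$. By (b), this path circles. So some edge of $H'$ and an adjacent edge lie over two sides of a triangle.

For every edge of $H'$ and every adjacent edge of $H$, test whether the two outer vertices are adjacent in $G$. By (c), this detects triangles in $\tilde O(nD^2/\kappa^{1/2})$ time, contradicting Lemma 2.3. ∎

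## 4 Radius $2-\varepsilon$ hardness from Triangle Detection

### 4.1 Overview

We build a graph with a set of *centers*. Each center $c$ has a potential $\varphi_c$, with $\varphi_c(c)=N$. Each vertex $f$ has a negation $-f$, with $\varphi_c(-f)=-\varphi_c(f)$. If $G$ is triangle-free, every potential changes by at most $1$ along an edge, so $d(f,c)+d(c,-f)\ge2N$. Gluing two copies along the centers then gives radius at least $2N$.

A vertex is a list of signed, weighted *entries*, each describing part of a center. To walk from $c$ to $f$ in $N$ steps, we let a positive entry for $c$ fade out while the entries of $f$ fade in. Along such walks the $i$-th largest weight stays at most $N/2^{i-1}$. So $O(\log N)$ entries suffice, which is the source of the exponential rate.

The walk is blocked if $f$ has a negative entry that resembles $c$. A triangle gives one center a way out. By following a hidden line through a *gate*, its entry quickly comes to describe a different center.

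The difficulty is the size. Any information carried through a gate multiplies the size of that gate, and Lemma 3.1 saves only a factor $\kappa$. If the heaviest entry of $f$ has weight $N-x$, the first $x$ steps carry nothing about $f$. We therefore use $k$ *fine* gates, one for each scale of $x$. A fine gate escapes every entry except possibly the heaviest. For that entry we use one *top* gate, whose saving pays for carrying all the fine information.

### 4.2 The gates

Fix $R=2^{14}+1$, and let $\mu$ be given by Lemma 3.1. Given $\tau_0$, let $L_0$ be the least power of two that is at least $1/(\mu\tau_0)$. Choose $\tau_0>0$ so small that $\tau_0\ln(RL_0)\le0.01$. These constants do not depend on $k$.

Let $k$ be sufficiently large, and put $N=2^{5k+7}$ and $g=5k+9$. We use *components* $j=0,\dots,k$. Component $0$ is the *top* component and has scale $x_0=N/2$. For the *fine* components $1\le j\le k$, put
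$$x_j=2N/4^j,\qquad\tau_j=\tau=\frac{\mu\tau_0}{1000k},\qquad L_j=8^k.$$
For every $j$, let
$$d_j=\lceil\tau_j\ln D\rceil,\qquad J_j=\lceil1/(\mu\tau_j)\rceil,\qquad\lambda_j=x_j/256.$$
Then $J_j\le L_j$, and $L_j$ divides $\lambda_j$. For $j\ge1$ we also have $L_j\ge4^k(J_j+1)$, since $J_j$ grows only linearly in $k$.

The *ports* of component $j$ are the elements of $\mathbb Z_R^{d_j}$. Two ports are *far* if their distance is at least $R/10$. A torus point $y\in\mathbb Z_{RL_j}^{d_j}$ belongs to the port $\lfloor y/L_j\rfloor$.

For every $u\in U$ and every $j$, choose a uniform torus point $y_j(u)$ and $g$ uniform directions $\theta_{j,1}(u),\dots,\theta_{j,g}(u)$, all independently. Let $c_j(u)$ be the port of $y_j(u)$. For $j\ge1$, define the context $z_j(u)=(c_i(u))_{i\ne j}$. For $j=0$ the context is trivial.

Apply Lemma 3.1 to $(z_j,y_j,\theta_{j,i})$, with parameters $\tau_j,L_j$, to obtain graphs $H_{j,i}$. Its condition on $Z$ holds because, writing $d=d_1$,
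$$(RL_0)^{d_0}=O(D^{0.01}),\qquad Q:=R^{20kd}(RL_1)^d=O(D^{200k\tau})=O(D^{\mu\tau_0/5}).\tag{1}$$

The *gate* $X_j$ is built from the ports, the torus points, and $H_{j,1},\dots,H_{j,g}$ as follows.

1. Join each torus point to its port by a path of length $L_j$.
2. Join each node of each $H_{j,i}$ to its location by a path of length $J_j$.
3. Subdivide every edge into $\lambda_j/L_j$ edges.

The vertices on the subdivided paths of step 1 are *public*. All other vertices are *private*, and inherit the context of their nodes of $H_{j,i}$. No port is adjacent to a port or to a private vertex.

The paths of steps 1 and 2 form a forest rooted at the ports. Extend it to a spanning forest by hanging the interior of each subdivided edge of $H_{j,i}$ from one endpoint. Let $\operatorname{ht}(v)$ be the distance in this forest from $v$ to its root.

**Lemma 4.1.** W.h.p., the following hold for every $j$.

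- **(G1)** Every vertex has $\operatorname{ht}(v)\le3\lambda_j$. For $j\ge1$, every private vertex has a public ancestor within $x_k$ steps.
- **(G2)** If $G$ is triangle-free, far ports are at distance at least $6x_j$ in $X_j$.
- **(G3)** Suppose a fixed $u\in U$ is in a triangle. Given fewer than $g$ ports, there is a walk of length at most $7\lambda_j$ from $c_j(u)$ to a port far from all of them. Its private vertices have context $z_j(u)$.

*Proof.* A private vertex is within $(J_j+1)\lambda_j/L_j$ forest steps of a torus point. This gives (G1).

For the other two parts, measure lengths before the subdivision, and give port $p$ the location $L_jp$. A simple path between ports consists of paths from step 1 and excursions into the graphs $H_{j,i}$. The former have length $L_j$ and move the location by at most $L_j$. An excursion has length $2J_j+\ell$ and, if $G$ is triangle-free, moves it by at most $\ell+J_j$. So a path between far ports has length at least $L_jR/10$. After subdivision this is $\lambda_jR/10\ge6x_j$, proving (G2).

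By Lemma 3.1(a), each of the $g$ ports $c_j(u)+\theta_{j,i}(u)$ is reachable by a walk of length $5L_j+2J_j\le7L_j$ with the right context. By Lemma 2.1, these ports are pairwise at distance at least $R/5$. So each given port fails to be far from at most one of them. This proves (G3). ∎

### 4.3 The graph

An *entry* consists of a sign, a *weight* $w\in\{0,\dots,N\}$, and a *depth* $a_j\in\{0,\dots,N\}$ for each component $j$. If $a_j>0$, the entry also *stores* a vertex $v_j$ of $X_j$. Component $j$ is *active* if $a_j\ge w$. An entry is *rich* if it stores the top component or more than three fine components.

For $y\ge0$, let $j(y)$ be the largest $j\in\{1,\dots,k\}$ with $x_j\ge y$, or $1$ if there is none. In particular, $j(y)=1$ for $y>N/8$.

**States.** A *state* is a possibly empty list of entries $e_1,\dots,e_r$, with weights $w_1\ge\dots\ge w_r\ge1$, that satisfies the rules below. Its *window* is $x=N-w_1$, or $x=N$ if it is empty.

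- **(S1)** $w_i\le N/2^{i-1}$ for all $i$, and any two weights sum to at most $N$.
- **(S2)** In $e_i$, component $j(y)$ is active for every $y\in[x,x+w_i]$.
- **(S3)** At most four entries are rich.
- **(S4)** If $x\le N/8$, the top component is active in $e_1$ and is stored by no other entry.
- **(S5)** All stored vertices are ports, except possibly one vertex $v_j$ in $e_1$. In that case all depths of $e_1$ equal $N$, and $x+\operatorname{ht}(v_j)\le x_j/8$.
- **(S6)** If this $v_j$ is private and $j\ge1$, then $r=1$ and the other stored vertices form the context of $v_j$.

We call the states in (S6) *confined*. By (S1), a state has fewer than $g$ entries, and $w_i\le\min(x,N/2)\le x_{j(x)}$ for $i\ge2$.

**Moves.** The following operations apply to arbitrary lists of entries. There are three *free operations*.

- **(F1)** Append or delete an entry of weight $0$ at the end of the list.
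- **(F2)** If the last entry has weight $w\ge1$, change one of its depths from a value at least $w$ to another such value.
- **(F3)** Swap two consecutive entries, of weights $w,w'$. This is allowed if they have the same sign. It is also allowed if, for some $j$ with $w+w'\le2x_j$, both have $a_j\ge w+w'$ and they store far ports in component $j$.

A *step* modifies all entries at once, keeping their order and signs. In each entry, the numbers $w$ and $w-a_0,\dots,w-a_k$ change by at most $1$ each. A vertex $v_j$ that is stored both before and after either stays fixed or moves to a neighbor in $X_j$. It may move only if the weight is at least $N-x_j$ both before and after.

A *move* between two states is a sequence of free operations and at most one step. Its intermediate lists must have at most $g$ entries, and store only vertices that occur in the two states. So one can test whether two given states are related by a move in $\tilde O(1)$ time.

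Let $\mathcal S$ be the graph on the states whose edges are the moves, except that confined states are joined only to one-entry states. For a tuple $c=(c_0,\dots,c_k)$ of ports, the *center* $c$ is the state with one positive entry that has weight $N$, has all depths $N$, and stores $c$. The final graph $G^*$ consists of two copies of $\mathcal S$ with corresponding centers identified.

### 4.4 NO case

**Lemma 4.2.** If $G$ is triangle-free, then $G^*$ has radius at least $2N$.

*Proof.* Fix a center $c$. For an entry $e$, define
$$F(e)=\min\Big(w,\ \min_{j:\,a_j>0}\max\big(w-a_j,\ \min(N,w+x_j)-d_{X_j}(v_j,c_j)\big)\Big).$$
Define the potential $\varphi_c$ of a list by starting from $\varphi=0$ and reading the entries from last to first. A positive entry replaces $\varphi$ by $\max(\varphi,F(e))$. A negative entry replaces it by $\min(\varphi,-F(e))$.

Clearly $\varphi_c(c)=N$. Flipping all signs of a state $f$ gives a state $-f$ with $\varphi_c(-f)=-\varphi_c(f)$.

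*A step changes $\varphi_c$ by at most $1$.* Including a component with $a_j=0$ in the minimum, with any vertex $v_j$, does not change $F$. So we may assume that the same components are stored before and after. If $v_j$ stays fixed, $\min(N,w+x_j)$ changes by at most $1$. If $v_j$ moves, this quantity stays equal to $N$, and the distance changes by at most $1$. Thus every argument of the minima and maxima changes by at most $1$.

*Free operations preserve $\varphi_c$.* The last entry matters only through $\max(0,F(e))$. This is $0$ when $w=0$, and it is unaffected by changing $w-a_j$ among nonpositive values. That handles (F1) and (F2).

In (F3), updates of the same sign commute. Otherwise, by (G2), one of the two far ports is at distance at least $3x_j$ from $c_j$. Say it belongs to the entry $e$ of weight $w$. Then
$$F(e)\le\max(w-a_j,\;w-2x_j)\le-w'\le-F(e').$$
The maps $\max(\cdot,a)$ and $\min(\cdot,b)$ commute when $a\le b$, so the two updates commute.

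Now take a state $f$ in one copy of $\mathcal S$, and $-f$ in the other. Every path between them contains a center $c$. Its length is therefore at least $(N-\varphi_c(f))+(N+\varphi_c(f))=2N$. ∎

### 4.5 YES case

**Lemma 4.3.** If $G$ has a triangle, then $G^*$ has radius at most $N+x_k$.

*Proof.* Let $u$ be as in (G3), and let $c^*=(c_0(u),\dots,c_k(u))$. We show that every state $f$ is within distance $N+x_k$ of $c^*$ in $\mathcal S$.

**Decay.** To *decay* a state, lower all weights by $1$, delete the entries of weight $0$, and move a stored non-port vertex to its parent. Depths are unchanged. This preserves (S1)–(S6): the intervals in (S2) shrink, and the sum in (S5) stays constant. A nonempty state is adjacent to its decay.

By decaying $x_k$ times and using (G1), we may assume that $f$ is not confined and has window $x\ge x_k$. It remains to reach such an $f$ in $N$ moves.

Call the entries $e_i$ of $f$ *old*, and let $w_i$ be their weights in $f$. Call $f$ *narrow* if $x\le N/8$. Put
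$$j^*=j(x),\qquad\hat x=\min(x,N/8),\qquad I=\{j(y):\hat x\le y\le5\hat x\}.$$
Then $|I|\le3$, $j^*\in I$ and $x_{j^*}\le4x$.

**The path.** For $s=N,\dots,0$, form $f_s$ by decaying $f$ exactly $s$ times and, if $s>0$, inserting a positive *source* entry of weight $s$. The source precedes $e_i$ exactly when $s>w_i-s$.

The source has depth $N$ in the components of $I$. In the other components it has depth $\min(N,2(s-\hat x)_+)$, where $t_+=\max(t,0)$. We make one exception, for the top component when $f$ is narrow:

- While the source precedes $e_1$ (that is, $2s>w_1$), the source has $a_0=N$, and $e_1$ has $a_0=2(w_1-s-N/8)_+$.
- Afterwards, $e_1$ has its original $a_0$, and the source has $a_0=2(s-N/8)_+$.

At $s=N$ the source stores $c^*$. As $s$ decreases, its vertex $v_{j^*}$ follows the walk of (G3), one edge per move. It stops at a port far from the roots of all vertices that $f$ stores in component $j^*$. If $f$ is narrow, $v_0$ then does the same in the top gate. After this, no vertex of the source moves.

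Thus $f_N=c^*$ and $f_0=f$.

**Each $f_s$ is a state.** Its window is $x'=\min(x+s,N-s)$.

*(S1).* Entries before the source keep their positions. If the source is in position $p>1$, then $s\le w_{p-1}/2\le N/2^{p-1}$. An entry $e_i$ after the source moves to position $i+1$, and has weight $w_i-s\le w_i/2\le N/2^i$. The weights of the source and $e_i$ sum to $w_i\le N$.

*(S2).* For a surviving old entry, $[x',x'+w_i-s]\subseteq[x,x+w_i]$, and its fine depths are unchanged. If $s\ge2\hat x$, all fine components of the source are active. If $s<2\hat x$, then $[x',x'+s]\subseteq[\hat x,x+4\hat x]$. Every $y$ in this interval has $j(y)\in I$: either $x=\hat x$, or $I=\{1,2\}$ and $y\ge N/8$.

*(S3).* If $s\le\hat x$, the source is not rich, and no old entry has become rich. If $s>\hat x$, then $s>x$ or $s>N/8$. In both cases at most three old entries survive, by (S1).

*(S4).* Suppose $x'\le N/8$. If $f$ is not narrow, then $s\ge7N/8$, and the source is alone with $a_0=N$. If $f$ is narrow, the first entry is the source or $e_1$, and its top component is active. The other of these two has weight at most $N/8$, so it has $a_0=0$. The remaining old entries never stored the top component.

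*(S5), (S6).* The walk in the fine gate ends within $7\lambda_{j^*}\le x$ moves. During this time the source is alone, and its other vertices form the context $z_{j^*}(u)$. The walk in the top gate ends within $14\lambda_0$ moves of the start. So while the source is inside a gate $X_j$,
$$x'+\operatorname{ht}(v_j)\le17\lambda_j\le x_j/8,$$
and all its depths equal $N$. If $e_1$ still stores a non-port vertex, it is first in the list and satisfies (S5) as in the decay. This vertex is not private in a fine gate, because $f$ is not confined.

**Consecutive states are adjacent.** To pass from $f_s$ to $f_{s-1}$:

1. append, with weight $0$, the old entries that have $w_i=s$;
2. swap the source past the old entries that have $2s>w_i\ge2(s-1)$;
3. take a step;
4. if $s=1$, delete the source, which is now last and has weight $0$.

In the step, each weight changes by $1$, and each depth changes by $0$, $1$ or $2$ in the same direction. So $w-a_j$ changes by at most $1$. By (S5), vertices move only at permitted weights.

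It remains to justify the swaps. When the source passes $e_i$, their weights sum to $w_i$. Both weights are at most $N/2+1$, so both entries store only ports.

Suppose $i\ge2$, or $f$ is not narrow. Then $w_i\le2x_{j^*}$. In component $j^*$, the source has depth $N$, and $e_i$ has depth at least $w_i$ by (S2). Their ports are far, so (F3) applies.

Finally, suppose $i=1$ and $f$ is narrow. Then $s>w_1/2>x$, so the list consists of the source and $e_1$ only. Both have weight at least $N/4$, and $2(w-N/8)\ge w$ for such weights $w$. Use (F2) to restore the original top depth of $e_1$, which is at least $w_1$ by (S4). Swap the two entries using the top component, which is allowed since $w_1\le2x_0$. The source is now last, so (F2) can lower its top depth to $2(s-N/8)$. ∎

### 4.6 Size and running time

**Lemma 4.4.** The graph $G^*$ has size $O(nD^{2-\mu\tau})$ and can be built in $\tilde O(nD^{2-\mu\tau})$ time.

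*Proof.* There are $O(1)$ choices for the signs, weights and depths of a state. By (S3), a state stores at most $4k+3g\le20k$ fine vertices, and at most one is not a port. By (1), a state that is not confined therefore has $O(Q)$ possibilities, apart from its top vertices. We count edges in three groups.

*Both ends store only public vertices.* A state stores at most four top vertices. So there are $O(Q\cdot D^{0.04})=O(D^{0.05})$ such states, and $O(D^{0.1})$ pairs of them.

*One end stores a private top vertex $v_0$.* A move cannot erase $v_0$, since its weight and depth are at least $15N/16$. The other end therefore stores $v_0$ or a neighbor of it, which is not a port. By (S5) and (S4), neither end stores another top vertex. The gate $X_0$ has size $O(nD^{2-\mu\tau_0})$, so the number of candidate pairs is
$$O(nD^{2-\mu\tau_0}Q^2)=O(nD^{2-\mu\tau_0/2}).$$

*One end is confined, with private vertex $v_j$.* Its other stored vertices are determined by the context of $v_j$. The other end has one entry, which stores $v_j$ or a non-port neighbor of it. By (S5) its other stored vertices are ports, and they are unchanged because no two ports are adjacent. So the number of candidate pairs is linear in the size of $X_j$, which is $O(nD^{2-\mu\tau})$.

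The same counts bound the number of states. In each group we can enumerate the candidate pairs and test each in $\tilde O(1)$ time. ∎

**Proof of Theorem 1.2.** Build $G^*$. If it is disconnected, report that $G$ is triangle-free, as Lemma 4.3 permits. Otherwise subdivide every edge into $q\ge2$ edges, for a constant $q$. The resulting graph has a linear number of edges.

By Lemmas 4.2 and 4.3, w.h.p. its radius is at most $q(N+x_k+1)$ if $G$ has a triangle, and at least $q(2N-1)$ otherwise. Since $x_k=2N/4^k$, the ratio exceeds $2-2^{-k}$. Taking $q$ large absorbs any constant additive error.

Write $\mu\tau=c_1/k$, where $c_1=\mu^2\tau_0/1000$ is independent of $k$. Put $c=c_1/(2(A+2))$. The graph has $m=O(nD^{2-c_1/k})=O(D^{A+2})$ edges. An $O(m^{1+c/k})$-time approximation would therefore detect triangles in $O(nD^{2-c_1/(2k)})$ time, contradicting Lemma 2.3.

This proves the theorem for all $k\ge k_0$, for some constant $k_0$. An algorithm for a smaller $k$ is also a $(2-2^{-k_0})$-approximation, so replacing $c$ by $c/k_0$ covers all $k\ge1$. ∎

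## A Reduction to thin graphs

**Proof of Lemma 2.3.** Let $G_0$ be an instance of the problem in Hypothesis 1.1. By taking three copies of each vertex, we may assume that it is tripartite, with $n_0$ vertices and degrees at most $\Delta=\Theta(n_0^\gamma)$. The *codegree* of two vertices is their number of common neighbors.

**Removing dense pieces.** Process the vertices $x$ one at a time. Sample each current neighbor of $x$ with probability $C\Delta^{-0.9}\log n_0$, for a large constant $C$, and scan the neighbors of the sample. In $\tilde O(\Delta^{1.1})$ time this yields a list $T(x)$ with the following properties, w.h.p. for all $x$. It contains every $x'\ne x$ whose current codegree with $x$ is at least $2\Delta^{0.9}$, and only vertices whose codegree with $x$ is at least $\Delta^{0.9}$.

If $|T(x)|\le\Delta^{0.9}$, keep the list. Otherwise let $S$ be the neighborhood of $x$, and let $S'$ consist of $x$ and $\lceil\Delta^{0.9}\rceil$ members of $T(x)$. There are at least $\Delta^{1.8}/2$ edges between $S$ and $S'$. Test whether any of them lies in a triangle, distinguishing two kinds of third vertex $z$.

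- If $z$ has at most $\Delta^{3/4}$ neighbors in $S$, try all pairs of its neighbors in $S$ and $S'$. Over all such $z$, this takes $O(\Delta^{3/4}\cdot\Delta^2)$ time.
- There are at most $\Delta^{5/4}$ other vertices $z$. Handle them with $O(\Delta^{1/4})$ products of $\Delta\times\Delta$ matrices. This takes $O(\Delta^{2.75})$ time, since the matrix multiplication exponent is below $2.5$.

If a triangle is found, stop. Otherwise delete all edges between $S$ and $S'$, which isolates $x$, and set $T(x)=\emptyset$. There are $O(n_0\Delta^{-0.8})$ such deletions, so this phase takes $O(n_0\Delta^{1.95})$ time.

Codegrees only decrease. At the end, every list has size at most $\Delta^{0.9}$, and every pair $x,x'$ of codegree at least $2\Delta^{0.9}$ has $x'\in T(x)$.

**Slicing.** Give each vertex a uniform color from a set of $P=\lceil\Delta^{0.95}\rceil$ colors. For each choice of one color per part, form the induced subgraph, called a *slice*. Every triangle lies in one slice. The disjoint union of the slices has $n=n_0P^2$ vertices and $O(n_0\Delta P)$ edges. W.h.p. its degrees are at most $D=2\Delta^{0.05}$.

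Call a copy of $x$ *bad* if its slice contains a member of $T(x)$. Each copy is bad with probability at most $\Delta^{-0.05}$. The copies of $x$ form a $P\times P$ array, in which a member of $T(x)$ spoils a row, a column, everything or nothing. So all bad copies can be found in $O(n)$ time. Test each for a triangle in $O(D^2)$ time, and delete it. This takes $O(nD)=O(n_0\Delta^{1.95})$ expected time.

Any two remaining vertices of a slice had codegree below $2\Delta^{0.9}$ before slicing. By a Chernoff bound, w.h.p. all such pairs now have codegree $O(\log n_0)\le D^{0.1}$. The remaining graph is therefore $(n,D)$-thin, and $n\le D^A$ for an integer $A$ depending only on $\gamma$.

Finally, $nD^2=O(n_0\Delta^2)$. An $O(nD^{2-\eta})$-time algorithm for thin graphs would thus solve $G_0$ in expected time $\tilde O(n_0\Delta^{1.95}+n_0\Delta^{2-\eta/20})$. Truncating long runs and repeating gives a bounded-error algorithm that contradicts Hypothesis 1.1. ∎
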